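\documentclass[11pt]{article}

\usepackage[letterpaper,left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}

\title{Coloring $K_t$-Minor-Free Graphs with $3t-5$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Norin and Steiner proved that the chromatic number of $K_t$-minor-free graphs
is linear in $t$, and Postle and Wood obtained the bound $30(t-1)$. We improve
this to $3t-5$. The proof is short and self-contained: we grow two complete
minor models at the same time and allow them to overlap. The same method shows
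that every graph with no odd $K_t$ minor is $(3t-3)$-colorable.
\end{abstract}

\section{Introduction}

We consider only finite simple graphs, and $\chi(G)$ stands for the chromatic
number of $G$. A graph is \emph{$K_t$-minor-free} if none of its subgraphs can
be contracted to the complete graph $K_t$.

The study of the chromatic number of these graphs goes back to a conjecture
from 1943.

\begin{conjecture}[Hadwiger's Conjecture~\cite{hadwiger}]\label{conj:hadwiger}
If $t\geq1$ is an integer and $G$ is $K_t$-minor-free, then $\chi(G)\leq t-1$.
\end{conjecture}

Conjecture~\ref{conj:hadwiger} holds for
$t\leq6$~\cite{appel-haken,hadwiger,rst,wagner}, but
OpenAI~\cite{openai-counter} recently constructed counterexamples for large
$t$. A refinement by Ryan (see~\cite[Section~1.1]{postle-wood}) shows that
$(3/2-o(1))t$ colors may be needed. It remains to determine how many colors
suffice.

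Kostochka~\cite{kostochka} and Thomason~\cite{thomason} gave the bound
$O(t\sqrt{\log t})$. It was lowered to $t(\log t)^{1/4+o(1)}$ by Norin, Postle
and Song~\cite{nps}, to $O(t\log\log t)$ by Delcourt and
Postle~\cite{delcourt-postle}, to $O(t\sqrt{\log\log t})$ by Lin~\cite{lin} and
independently by Liu and Luo, and to $O(t\log\log\log t)$ by Liu and
Luo~\cite{liu-luo}. Norin and Steiner~\cite{norin-steiner} then proved the
Linear Hadwiger Conjecture, that is, a bound $Ct$, with $C$ estimated at
$10^{100}$. OpenAI~\cite{openai-list} proved a linear bound for list coloring.
The best constant we know of was obtained by Postle and Wood.\footnote{The
version of~\cite{postle-wood} dated December 7, 2026 has $200$ in place of
$30$. Our section references are to that version.}

\begin{theorem}[Postle--Wood~\cite{postle-wood}]\label{thm:pw}
If $t\geq2$ is an integer and $G$ is $K_t$-minor-free, then
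$\chi(G)\leq30(t-1)$.
\end{theorem}

These linear bounds are proved by first coloring graphs with few vertices and
then passing to all graphs, in the framework of~\cite{delcourt-postle}. We
color the whole graph directly and obtain the following improvement of
Theorem~\ref{thm:pw}.

\begin{theorem}\label{thm:main}
If $t\geq2$ is an integer and $G$ is $K_t$-minor-free, then
\[
  \chi(G)\leq3t-5.
\]
\end{theorem}

This also improves the bound $(4+\varepsilon)t$ that Norin and
Steiner~\cite{norin-steiner} proved for large $t$ and graphs with at most
$t(\log t)^{1/2-\varepsilon}$ vertices.

Steiner~\cite{steiner} showed that any bound for $K_t$-minor-free graphs
extends, at the cost of a factor $2$, to the larger class of graphs with no odd
$K_t$ minor (defined in Section~\ref{sec:main-proof}). For our bound this
factor can be avoided.

\begin{theorem}\label{thm:odd}
If $t\geq2$ is an integer and $G$ has no odd $K_t$ minor, then
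\[
  \chi(G)\leq3t-3.
\]
\end{theorem}

Together with the lower bound above, and the earlier one of K\"uhn, Sauermann,
Steiner and Wigderson~\cite{kssw} for odd minors, these theorems place the
optimal coefficient of $t$ between $3/2$ and $3$ in both problems. We do not
determine it. In particular, we have not been able to prove the bound $2(t-1)$,
which is known for fractional coloring~\cite{reed-seymour}. We do prove its
half-integral relaxation. Let $G[K_2]$ be obtained from $G$ by replacing every
vertex with two adjacent twins. A $K_s$ minor of $G$ gives a $K_{2s}$ minor of
$G[K_2]$, so the bound $2(t-1)$ would imply the next statement. Minors of such
blow-ups underlie the fractional Hadwiger number; see~\cite{fox,harvey-wood}.

\begin{theorem}\label{thm:half}
If $t\geq1$ is an integer and $G[K_2]$ is $K_t$-minor-free, then
$\chi(G)\leq t-1$.
\end{theorem}

Section~\ref{sec:preliminaries} contains the main argument.
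Theorems~\ref{thm:main}--\ref{thm:half} are proved in
Section~\ref{sec:main-proof}. None of the proofs depends on a cited result.

\section{Preliminaries}\label{sec:preliminaries}

Put $[k]:=\{1,\ldots,k\}$. Let $G$ be a graph. For $X\subseteq V(G)$, we write
$G[X]$ for the induced subgraph on $X$, and $N(X)$ for the set of vertices of
$G$ with a neighbor in $X$. The set $X$ is \emph{connected} if it is nonempty
and $G[X]$ is connected. Two sets $X,Y$ are \emph{adjacent} if
$N(X)\cap Y\neq\varnothing$. A \emph{model} is a possibly empty family of
pairwise disjoint, pairwise adjacent, connected sets. Thus $G$ is
$K_t$-minor-free exactly when every model in $G$ has at most $t-1$ members.

For $S,S'\subseteq V(G)$, an \emph{$S$--$S'$ link} is an induced path
$q_0q_1\ldots q_\ell$ whose only vertex in $S$ is $q_0$ and whose only vertex
in $S'$ is $q_\ell$. Its \emph{length} is $\ell$. For example, a shortest path
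from $S$ to $S'$ in an induced subgraph of $G$ is a link.

A \emph{constraint} is a pair $(X,c)$, where $X\subseteq V(G)$ and $c$ is a
color. A coloring of an induced subgraph of $G$ \emph{obeys} $(X,c)$ if it gives
no vertex of $N(X)$ the color $c$.

Our starting point is the proof of the following theorem.

\begin{theorem}[Reed--Seymour~\cite{reed-seymour}]\label{thm:rs}
If $t\geq2$ is an integer and $G$ is $K_t$-minor-free, then the fractional
chromatic number of $G$ is at most $2(t-1)$.
\end{theorem}

Reed and Seymour cover $G$ step by step with disjoint connected sets, in such a
way that the sets adjacent to any one uncovered component form a model. A step
either creates a new set or extends an old one along an induced path. If all
the sets could be made bipartite, then $2(t-1)$ colors would suffice, but
Scott, Seymour and Wood~\cite{ssw} showed that this is impossible in general.

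Suppose that each set owns two colors. When a set is extended along a link that
starts in its neighborhood, these colors can be used on every vertex of the
link except the first. Our idea is to color that vertex from a second model,
whose members own one color each. We use a link that joins the two models and
add it to both. Members of different models will then overlap, which is
harmless because we bound the size of each model separately.

Whenever two models are considered together, their members are treated as
distinct objects, even if they are equal as sets.

\begin{theorem}\label{thm:extension}
Let $t\geq2$ be an integer, let $G$ be $K_t$-minor-free, and let
$C\subseteq V(G)$ be connected. Let $\cA$ and $\cB$ be models in $G-C$. Suppose
that the members $X$ of $\cA$ and $\cB$ are assigned pairwise disjoint sets
$\Phi(X)\subseteq[3t-5]$ such that
\[
  |\Phi(A)|\leq2\quad(A\in\cA),\qquad |\Phi(B)|\leq1\quad(B\in\cB).
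\]
Then $G[C]$ has a proper coloring with colors from $[3t-5]$ that obeys $(X,c)$
for every member $X$ of either model and every $c\in\Phi(X)$.
\end{theorem}

The proof of Theorem~\ref{thm:extension} follows Lemma~\ref{lem:link}.

All our inductions color a nonempty set $T\subseteq C$, strengthen the
constraints, and pass to the components of $G[C\setminus T]$. The first lemma
records what must be checked in such a step.

\begin{lemma}\label{lem:glue}
Let $T\subseteq C\subseteq V(G)$, let $\cK$ and $\cK'$ be sets of constraints,
and let $\varphi$ be a proper coloring of $G[T]$ that obeys $\cK$. Suppose that
\begin{enumerate}
\item[\textup{(a)}] for every $(X,c)\in\cK$ there is $(X',c)\in\cK'$ with
$X\subseteq X'$, and
\item[\textup{(b)}] for every $u\in T$ there is $(X',\varphi(u))\in\cK'$ with
$u\in X'$.
\end{enumerate}
If each component of $G[C\setminus T]$ is given a proper coloring that obeys
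$\cK'$, then these colorings and $\varphi$ together form a proper coloring of
$G[C]$ that obeys $\cK$.
\end{lemma}

\begin{proof}
By (a), the colorings of the components obey $\cK$. By (b), no neighbor in
$C\setminus T$ of a vertex $u\in T$ has color $\varphi(u)$. Every other edge of
$G[C]$ lies inside $T$ or inside one component.
\end{proof}

To find a link between the two models, we first pass to a connected set in
which some member has only one neighbor.

\begin{lemma}\label{lem:pivot}
Let $C$ be a connected set, and let $S_1,\ldots,S_m$ be nonempty subsets of
$C$, where $m\geq1$. Then there is a connected set $W\subseteq C$ that meets
every $S_i$ and meets some $S_j$ in exactly one vertex.
\end{lemma}

\begin{proof}
Let $W\subseteq C$ be a minimal connected set meeting every $S_i$. If $|W|=1$,
we are done. Otherwise, let $v$ be a leaf of a spanning tree of $G[W]$. The set
$W\setminus\{v\}$ is connected, so it misses some $S_j$. Hence
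$W\cap S_j=\{v\}$.
\end{proof}

The next lemma will give either a new member for one model or a link along
which both models can grow.

\begin{lemma}\label{lem:link}
Let $C$ be a connected set, and let $\cS$ and $\cS'$ be possibly empty families
of nonempty subsets of $C$. Then at least one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] some vertex of $C$ lies in all members of $\cS$ or in all
members of $\cS'$;
\item[\textup{(ii)}] $G[C]$ contains an $S$--$S'$ link of positive length for
some $S\in\cS$ and $S'\in\cS'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails, so both families are nonempty. Let $W$ be given by
Lemma~\ref{lem:pivot} for the members of $\cS\cup\cS'$. By symmetry, we may
assume that $W\cap S=\{v\}$ for some $S\in\cS$. As (i) fails, some $S'\in\cS'$
does not contain $v$. A shortest path in $G[W]$ from $v$ to $W\cap S'$ has
positive length and meets $S$ only in $v$. It is the required link.
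\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
We use induction on $|C|$. A member that is not adjacent to $C$ imposes no
condition on $G[C]$, so we discard all such members. Now $\cA\cup\{C\}$ and
$\cB\cup\{C\}$ are models. Hence $|\cA|,|\cB|\leq t-2$, and
\[
  2|\cA|+|\cB|\leq3t-6.
\]
Enlarging the sets $\Phi(X)$ only strengthens the conclusion. We may therefore
assume that they are pairwise disjoint, with $|\Phi(A)|=2$ for all $A\in\cA$ and
$|\Phi(B)|=1$ for all $B\in\cB$. Some color $\gamma\in[3t-5]$ still belongs to
none of them.

Apply Lemma~\ref{lem:link} to the families
\[
  \cS:=\{N(A)\cap C:A\in\cA\},\qquad \cS':=\{N(B)\cap C:B\in\cB\}.
\]

Suppose first that (i) holds, so some $v\in C$ has a neighbor in every member
of one of the two models. Put $T:=\{v\}$ and give $v$ the color $\gamma$, which
occurs in no constraint. Add $T$ to that model as a new member, with
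$\Phi(T):=\{\gamma\}$.

Suppose instead that (ii) holds. Then $G[C]$ contains an $N(A)$--$N(B)$ link
$q_0\ldots q_\ell$ with $\ell\geq1$, for some $A\in\cA$ and $B\in\cB$. Put
$T:=\{q_0,\ldots,q_\ell\}$. Give $q_0$ the color in $\Phi(B)$, and color
$q_1,\ldots,q_\ell$ alternately with the two colors in $\Phi(A)$. This coloring
of $G[T]$ is proper because the path is induced. It obeys the constraints
because $q_0\notin N(B)$, because $q_1,\ldots,q_\ell\notin N(A)$, and because
no other member owns any of these three colors. Replace $A$ by $A\cup T$ in
$\cA$ and $B$ by $B\cup T$ in $\cB$, keeping their sets of colors. Both new
sets are connected. Since $T\subseteq C$ is disjoint from all the old members,
each of the two families is still a model.

In both cases $T$ is nonempty, and the new models avoid $C\setminus T$ and
satisfy the hypothesis on $\Phi$. By induction, each component of
$G[C\setminus T]$, if there is any, has a proper coloring with colors from
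$[3t-5]$ that obeys the new constraints. No member has lost a vertex or a
color, and each vertex of $T$ lies in a member that owns its color. Thus
Lemma~\ref{lem:glue} gives the desired coloring of $G[C]$.
\end{proof}

\section{Proofs of main results}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:extension} to the vertex set of each component of $G$,
with $\cA=\cB=\varnothing$.
\end{proof}

For the other two theorems we must control the parity of the link. We use the
following variant of the parity lemma of Reed and Seymour~\cite{reed-seymour},
which finds a connected bipartite subgraph meeting given sets when no two of
them are joined by an odd link. The additional feature is the vertex $y$ in
(iii), which allows a detour that changes the parity.

\begin{lemma}\label{lem:parity}
Let $H$ be a connected graph, let $v\in V(H)$, and let $S_1,\ldots,S_m$ be
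nonempty subsets of $V(H)$, where $m\geq0$. Then at least one of the following
holds:
\begin{enumerate}
\item[\textup{(i)}] there is a connected set $T$ containing $v$ such that $H[T]$
is bipartite and the side containing $v$ meets every $S_i$;
\item[\textup{(ii)}] for some $i$, there is a $\{v\}$--$S_i$ link of odd length;
\item[\textup{(iii)}] for some $i$, there are a $\{v\}$--$S_i$ link $Q$ of even
length and a vertex $y\notin V(Q)\cup S_i$ whose neighbors on $Q$ are exactly
two consecutive vertices. Moreover, for some $j$, there is an $S_i$--$S_j$ link
of odd length.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (ii) fails. Let $T$ be a minimal connected set that contains $v$
and meets every $S_i$. All paths and distances below are taken in $H[T]$, and
$d(u)$ is the distance from $v$ to $u$. For every $i$, a shortest path from $v$
to $S_i$ is a link, and so has even length. Consequently, if no edge joins two
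vertices at the same distance from $v$, then (i) holds.

We may thus choose an edge $xy$ with $d(x)=d(y)\geq1$. Let $D_x$ be the vertex
set of the component of $H[T]-x$ that contains $v$. By the minimality of $T$,
the set $D_x$ misses some $S_i$. A shortest path from $v$ to $S_i$ must then
pass through $x$; let $R_x$ be its subpath from $x$ to $S_i$. If $R_x-x$ is
nonempty, it is a path in $H[T]-x$ that ends outside $D_x$. Therefore
\begin{equation}\label{eq:beyond}
  \text{no vertex of $R_x-x$ lies in $D_x$ or has a neighbor in $D_x$.}
\end{equation}
Define $D_y$, $S_j$ and $R_y$ in the same way from $y$. The lengths of $R_x$ and
$R_y$ both have the parity of $d(x)$.

Let $P$ be a shortest path from $v$ to $y$, and let $z$ be the neighbor of $y$
on $P$. Since $d(x)=d(y)$, the path $P$ avoids $x$, so $V(P)\subseteq D_x$.
Following $P$, the edge $yx$, and $R_x$ gives a path of odd length from $v$
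that meets $S_i$ only in its last vertex. As (ii) fails, this path has a chord.
By~\eqref{eq:beyond}, the chord joins $x$ to $P-y$, and by comparing distances
it can only be $xz$. Let $Q$ consist of $P-y$, the edge $zx$, and $R_x$. Then
$Q$ is a $\{v\}$--$S_i$ link of even length, and the neighbors of $y$ on $Q$
are exactly $z$ and $x$. Also $y\notin S_i$, since $y\in D_x$.

By symmetry $x\in D_y$, so $R_y$ avoids $x$. As $R_y$ starts at $y\in D_x$, it
follows that $V(R_y)\subseteq D_x$. Likewise $V(R_x)\subseteq D_y$. Hence $R_y$
misses $S_i$ and $R_x$ misses $S_j$. By~\eqref{eq:beyond} and its analogue for
$y$, the two paths are disjoint and $xy$ is the only edge between them.
Together with $xy$ they form an $S_i$--$S_j$ link of odd length, so (iii) holds.
\end{proof}

A \emph{signed set} is a nonempty set $X\subseteq V(G)$ with a partition
$(X^0,X^1)$ such that the edges between $X^0$ and $X^1$ form a connected
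spanning subgraph of $G[X]$. A single vertex, placed in either part, is
allowed. The vertices of $X^i$ have \emph{sign} $i$. An \emph{odd model} is a
family of pairwise disjoint signed sets such that, for any two members $X,Y$,
the sets $X^i$ and $Y^i$ are adjacent for some $i\in\{0,1\}$. The graph $G$ has
an \emph{odd $K_t$ minor} if it contains an odd model with $t$ members.

We now repeat the proof of Theorem~\ref{thm:extension} with two odd models. A
vertex that lies in both may have a different sign in each. Case~1 below is the
maximality argument for bipartite sets used by Steiner~\cite{steiner}.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
All colors in this proof are taken from $[3t-3]$. We prove the following
statement by induction on $|C|$. The theorem follows by applying it to each
component of $G$ with $\cA=\cB=\varnothing$.

\begin{quote}
Let $C$ be connected, and let $\cA$ and $\cB$ be odd models in $G-C$. Let
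$a_0(A),a_1(A)$, for $A\in\cA$, and $b(B)$, for $B\in\cB$, be pairwise distinct
colors. Then $G[C]$ has a proper coloring that obeys all the constraints
$(A^0,a_0(A))$, $(A^1,a_1(A))$ and $(B^0,b(B))$.
\end{quote}

Put $S_A:=N(A)\cap C$ for $A\in\cA$, and $S_B:=N(B^0)\cap C$ for $B\in\cB$.
Discard every member $X$ with $S_X=\varnothing$. In each case below, we color a
nonempty set $T\subseteq C$ and use it to enlarge the models. Every odd model
has at most $t-1$ members, so $2|\cA|+|\cB|\leq3t-3$ also after the
enlargement. Thus a new member can always be given \emph{fresh} colors, that
is, colors owned by no other member.

If $\cB=\varnothing$, let $T$ consist of any vertex of $C$, with sign $0$. Add
$T$ to $\cB$, and give this vertex a fresh color $b(T)$. In the cases below we
assume that $\cB\neq\varnothing$.

\smallskip
\noindent\emph{Case 1: some $v\in C$ lies in $N(A^i)\setminus N(A^{1-i})$, for
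some $A\in\cA$ and $i\in\{0,1\}$.}
Put $T:=\{v\}$, give $v$ the color $a_{1-i}(A)$, and add $v$ to $A^{1-i}$.

\smallskip
Assume from now on that Case~1 does not apply. Then every vertex of $S_A$ has
neighbors in both $A^0$ and $A^1$, for each $A\in\cA$. To \emph{merge} a signed
set $T\subseteq C$ into a member $X$ is to replace $(X^0,X^1)$ by
$(X^0\cup T^0,X^1\cup T^1)$. The result is a signed set if $X\in\cA$ and $T$
meets $S_X$, and also if $X\in\cB$ and $T^1$ meets $S_X$. In these situations
the family remains an odd model.

By Lemma~\ref{lem:pivot}, there is a connected set $W\subseteq C$ meeting all
the sets $S_A$ and $S_B$, with $W\cap S_X=\{v\}$ for some member $X$ of one of
the models. Apply Lemma~\ref{lem:parity} to $G[W]$, the vertex $v$, and the sets
$W\cap S_Y$, where $Y$ ranges over the other model.

\smallskip
\noindent\emph{Case 2: outcome \textup{(i)} holds.}
Sign the resulting set $T$ by its bipartition, with $v\in T^0$. Then $T^0$ is
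adjacent to $Y^0$ for every member $Y$ of the other model, so we can add $T$ to
that model as a new member. If $X\in\cB$, color $T^0$ and $T^1$ with fresh
colors $a_0(T)$ and $a_1(T)$, respectively. If $X\in\cA$, give $v$ a fresh color
$b(T)$, color $T^i\setminus\{v\}$ with $a_i(X)$ for $i\in\{0,1\}$, and also merge
$T$ into $X$. This coloring obeys the old constraints because
$T\cap S_X=\{v\}$.

\smallskip
\noindent\emph{Case 3: outcome \textup{(ii)} or \textup{(iii)} holds.}
Recall that $W\cap S_X=\{v\}$. Reversing the link from $v$ if necessary, we
obtain an $S_A$--$S_B$ link $Q=q_0\ldots q_\ell$ with $\ell\geq1$, for some
$A\in\cA$ and $B\in\cB$. If $\ell$ is odd, put $Q^+:=Q$. If $\ell$ is even, there
is a vertex $y\in C\setminus(V(Q)\cup S_A\cup S_B)$ whose neighbors on $Q$ are
exactly $q_j$ and $q_{j+1}$, for some $j$. We then form $Q^+$ by inserting $y$
between these two vertices. Put $T:=V(Q^+)$.

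Assign \emph{$B$-signs} alternately along $Q^+$, giving $q_\ell$ the sign $1$.
Since $Q^+$ has odd length, $q_0$ has $B$-sign $0$. Define \emph{$A$-signs} on
$T$ and a set $I\subseteq T$ as follows.
\begin{itemize}
\item If $\ell$ is odd, or if $\ell$ is even and $j=0$, let the $A$-signs
alternate along $Q^+$, and put $I:=\{q_0\}$. The only possible edge of $G[T]$
whose ends have equal $A$-signs is $q_0q_1$.
\item If $\ell$ is even and $j\geq1$, let the $A$-signs alternate along $Q$, and
give $y$ the $A$-sign of $q_{j+1}$. The only edge of $G[T]$ whose ends have
equal $A$-signs is $yq_{j+1}$. Let $u$ be the end of this edge with $B$-sign
$0$, and put $I:=\{q_0,u\}$. As $j\geq1$, the vertices $q_0$ and $u$ are
nonadjacent.
\end{itemize}
In either situation, both assignments make $T$ a signed set. The set $I$ is
independent and its vertices have $B$-sign $0$, so $I$ misses
$T\cap S_B=\{q_\ell\}$. The set $T\setminus I$ misses $T\cap S_A=\{q_0\}$, and
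the $A$-signs color it properly. Give the vertices of $I$ the color $b(B)$, and
give each vertex of $T\setminus I$ with $A$-sign $i$ the color $a_i(A)$. Merge
$T$ into $A$ with its $A$-signs, and into $B$ with its $B$-signs.

\smallskip
In every case, the coloring of $G[T]$ is proper and obeys the old constraints,
and the enlarged odd models avoid $C\setminus T$. The new constraints satisfy
(a) and (b) of Lemma~\ref{lem:glue}. That lemma and the induction hypothesis,
applied to the components of $G[C\setminus T]$, finish the proof.
\end{proof}

In $G[K_2]$, any two members of a model can pass through the same vertex of
$G$. One family, with one color for each member, is then enough.

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Call a list $X_1,\ldots,X_m$ of connected sets, with repetition allowed, a
\emph{half-integral model} if any two of the sets intersect or are adjacent,
and every vertex lies in at most two of them. If two sets share a vertex,
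assign them different twins of that vertex. This produces a model with $m$
members in $G[K_2]$, so $m\leq t-1$.

All colors in this proof are taken from $[t-1]$. It suffices to prove the
following statement, which we do by induction on $|C|$.

\begin{quote}
Let $C$ be connected, let $X_1,\ldots,X_m$ be a half-integral model in $G-C$,
and let $c_1,\ldots,c_m$ be distinct colors. Then $G[C]$ has a proper coloring
that obeys $(X_i,c_i)$ for every $i$.
\end{quote}

As before, we may assume that every set $S_i:=N(X_i)\cap C$ is nonempty.
Appending $C$ twice gives a half-integral model, so $m+2\leq t-1$ and there are
two fresh colors.

Either $G[C]$ contains an $S_i$--$S_j$ link of odd length for some $i,j$, or
some connected set $T\subseteq C$ meets every $S_i$ and induces a bipartite
graph. Indeed, if $m=0$, a single vertex serves as $T$. Otherwise,
Lemma~\ref{lem:pivot} gives a set $W$ that meets one of the $S_i$ in a single
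vertex $v$. Apply Lemma~\ref{lem:parity} to $G[W]$, $v$ and all the sets
$W\cap S_i$. Outcome (i) gives the set $T$, and each of (ii) and (iii) gives the
odd link.

Given an odd link $q_0\ldots q_\ell$ from $S_i$ to $S_j$, we necessarily have
$i\neq j$. Let $T$ be its vertex set. Color the link alternately with $c_j$ and
$c_i$, so that $q_0$ receives $c_j$ and $q_\ell$ receives $c_i$, and add $T$ to
both $X_i$ and $X_j$. Given a bipartite set $T$, color its sides with the two
fresh colors, and append $T$ to the list twice, once with each of these colors.
Either way, we have a proper coloring of $G[T]$ that obeys the old constraints,
and a half-integral model that avoids $C\setminus T$. The induction hypothesis
and Lemma~\ref{lem:glue} complete the proof.
\end{proof}

\medskip
\noindent\textbf{Statement of AI Use.}
The proofs and the text of this paper were produced by an AI system.

\end{document}
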